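\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nrd}{nrd}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\begin{document}

\title[Betti numbers of congruence manifolds]{Non-vanishing and growth of the first Betti\\ number of congruence hyperbolic three manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F75; Secondary 22E40, 57M50}

\begin{abstract}
Let $D=(a,b)$ be a quaternion division algebra over an arbitrary number field $E$. We prove that if $a$ can be chosen totally real, then small congruence lattices in $SL_1(D)$ have non-zero cuspidal cohomology, of dimension at least $\vol^{2/3-o(1)}$ along a tower. The hypothesis restricts $D$ at only finitely many primes, and is empty if $E$ has squarefree discriminant. It is also necessary for the existence of dihedral classes. For the solvable extensions treated by Rajan we obtain a power lower bound for every $D$. As a consequence, in every degree there are infinitely many trace fields over which all compact arithmetic hyperbolic three manifolds are commensurable with congruence manifolds of positive first Betti number.
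\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a number field with $r_2$ complex places, let $F$ be its maximal totally real subfield, and put $n=[E:F]$. Consider a quaternion division algebra $D$ over $E$, split at $s_1$ real places, and let $S$ be the set of finite places where it ramifies. We assume that $s=s_1+r_2$ is positive. Write $G=SL_1(D)$ and $G_\infty=G(E\otimes\R)$. The symmetric space $M=G_\infty/K_\infty$ is a product of $s_1$ hyperbolic planes and $r_2$ hyperbolic three spaces.

Fix a maximal order $\Lambda$ of $D$. For a non-zero ideal $\fn$ of $\cO_E$, let $\Gamma(\fn)$ be the group of elements of $1+\fn\Lambda$ of reduced norm one. A \emph{tower} will mean a sequence $M_j=\Gamma(\fn_j)\backslash M$, where the groups $\Gamma(\fn_j)$ are torsion-free and strictly decreasing. We write $H^*_{\rm cusp}$ for the part of the cohomology that comes from infinite dimensional representations of $G_\infty$. In degree one this is all of the cohomology.

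We shall use two conditions:
\begin{itemize}
\item[(A)] $D$ has a Hilbert symbol $(a,b)_E$ with $a\in F^\times$ and $b\in E^\times$.
\item[(B)] $E$ lies in a solvable Galois extension of $F$.
\end{itemize}

\begin{theorem}\label{main}
Suppose that {\rm (A)} or {\rm (B)} holds, and let $s\le i\le s+r_2$. Then $H^i_{\rm cusp}(\Gamma\backslash M,\C)\ne0$ for every sufficiently small congruence subgroup $\Gamma$. More precisely, there is a tower $(M_j)$ such that
\[
\dim H^i_{\rm cusp}(M_j,\C)\gg
\begin{cases}
\vol(M_j)^{2/3-o(1)}&\text{under {\rm (A)}},\\
\vol(M_j)^{2/3}/\log\vol(M_j)&\text{under {\rm (A)}, if $r_2=1$},\\
\vol(M_j)^{(n+2)/(3n)}&\text{under {\rm (B)}}.
\end{cases}
\]
\end{theorem}

Non-vanishing under (B) is the theorem of Rajan \cite{R2}, who added his descent criterion \cite{R1} to the base change method of Labesse and Schwermer \cite{LS}. Over general fields, the closest result is due to Clozel \cite{C} (see also \cite{Se}). He obtained non-vanishing by inducing algebraic Hecke characters, assuming that no $E_w$ with $w\in S$ contains a quadratic extension of $\Q_p$, where $p$ is the prime below $w$. His assumption implies (A), and under (A) we use his construction. The new points are that we determine exactly how far this construction reaches (Theorem~\ref{converse}), and that we count the classes produced by both methods.

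Clozel's assumption in general excludes infinitely many primes from $S$. By contrast, (A) can fail only at primes whose square divides the discriminant of $E/F$.

\begin{proposition}\label{local}
Condition {\rm (A)} holds if and only if every finite place $v$ of $F$ satisfies
\begin{itemize}
\item[$({\rm A}_v)$] some quadratic extension of $F_v$ embeds over $F_v$ in none of the fields $E_w$, $w\in S$, $w\mid v$.
\end{itemize}
In that case $a$ can be taken totally negative. Condition $({\rm A}_v)$ holds in each of the following cases:
\begin{enumerate}
\item the discriminant of $E/F$ has valuation at most one at $v$;
\item the places of $S$ above $v$ all have odd ramification index over $v$, or all have odd residue degree over $v$;
\item $n\le5$, unless $v\nmid2$ and $E_w/F_v$ is biquadratic for some $w\in S$ above $v$.
\end{enumerate}
Finally, {\rm (A)} holds if $D^\times/E^\times$ has an element of finite order at least three.
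\end{proposition}

For three manifolds we obtain the following. The last assertion uses Kedlaya's theorem \cite[Corollary 1.3]{Ke} that in each degree $d\geq 2$ and each signature there are infinitely many $S_d$-fields of squarefree discriminant.

\begin{corollary}\label{three}
Suppose that $r_2=1$ and $s_1=0$, so that $M$ is hyperbolic three space. If {\rm (A)} holds, there is a tower with
\[ b_1(M_j)\gg \vol(M_j)^{2/3}/\log\vol(M_j). \]
If $n=2$, then for every $D$ there is a tower with $b_1(M_j)\gg\vol(M_j)^{2/3}$. For each $d\ge2$ there are infinitely many fields $E$ of degree $d$, with one complex place and Galois group $S_d$, over which every $D$ satisfies {\rm (A)}.
\end{corollary}

Agol \cite{A} proved that every compact hyperbolic three manifold has a finite cover with $b_1>0$. His covers are not known to be congruence covers, and the congruence problem, whose first cases were settled by Millson \cite{M}, is still open. When $r_2=1$, all proper subfields of $E$ are totally real. The Galois group of the normal closure of $E/F$ is then primitive and contains a transposition, so it is $S_n$, and (B) means $n\le4$. As far as we know, the problem had not been solved for all $D$ over any such field with $n\ge5$.

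The best earlier growth rate we know of for compact congruence three manifolds is that of Kionke and Schwermer \cite{KS}. They obtained the exponent $1/2$ when $n=2$ and $D$ is defined over $F$, and the exponent $2/3$ for the non-compact Bianchi manifolds. The last part of Proposition~\ref{local} covers every cocompact arithmetic Kleinian group with an elliptic element of order at least three. Lackenby, Long and Reid \cite[Theorem 2.5]{LLR} had checked Clozel's assumption in the presence of $A_4$ or of certain dihedral subgroups.

One expects non-vanishing for all $E$ and $D$. We do not prove this: the case where (A) and (B) both fail remains open. Theorem~\ref{converse} shows that it cannot be settled with dihedral forms.

\begin{example}
Let $E$ be generated by a root of $x^5-3x+1$. The discriminant $-59083$ is negative and squarefree, so $r_2=1$ and every $D$ over $E$ satisfies (A). Modulo $2$ the polynomial is $(x^2+x+1)(x^3+x^2+1)$. The algebra ramified at the three real places and at the prime of norm $4$ satisfies neither (B) nor Clozel's assumption.

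Most quintic fields behave in this way. By Proposition~\ref{local}(3), every $D$ satisfies (A) unless $E\otimes\Q_p$ is the product of $\Q_p$ and its biquadratic extension for some odd $p$. This algebra has mass $1/(4p^2)$ in Bhargava's formula \cite[Theorem 1.3]{Bh}. Hence, among quintic fields with one complex place ordered by discriminant, those over which every $D$ satisfies (A) have density
\[ \prod_{p>2}\Bigl(1-\frac{p^2}{4(p^4+p^3+2p^2+2p+1)}\Bigr)>0.96. \]
An exception is the field defined by $x^5-x^3-17x+9$. This polynomial is $x(x^4-x^2+1)$ modulo $9$, so one completion is $\Q_3(\sqrt{-1},\sqrt3)$. Our results do not cover the algebras ramified there.
\end{example}

\section{General coefficients}

Let $V_k$ be the irreducible algebraic representation of $SL_2$ of dimension $k$. Choose an integer $k(v)\ge1$ for each real place $v$ of $F$, and put $V=\otimes_vV_{k(v)}$. Following \cite{LS,R2}, define a representation $\Psi(V)=\otimes_w\Psi(V)_w$ of $G_\infty$, where for $w\mid v$
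\[ \Psi(V)_w=\begin{cases}V_{k(v)}&\text{for $w$ real},\\
V_{k(v)}\otimes\bar V_{k(v)}&\text{for $w$ complex}.\end{cases} \]
Let ${\mathcal L}_{\Psi(V)}$ be the associated local system. Theorem~\ref{main} is the case $k(v)=1$ of the next result.

\begin{theorem}\label{coeff}
For every $V$, all the assertions of Theorem~\ref{main} hold with ${\mathcal L}_{\Psi(V)}$ in place of $\C$.
\end{theorem}

It is well known that no other irreducible coefficients need be considered (compare \cite{DR}). Indeed, let $W=\otimes_\sigma V_{k(\sigma)}$, indexed by the embeddings $\sigma:E\to\C$. If $H^*(\Gamma,W)\ne0$, then $k(\sigma)=k(\bar\sigma)$ by \cite{BW}, and the same holds for all ${\rm Aut}(\C)$-conjugates of $W$. So $k$ is invariant under all conjugates of complex conjugation, and depends only on $\sigma|_F$.

For a quadratic extension $E'/E$ and a unitary Hecke character $\theta$ of $E'$, let $\Pi(\theta)$ be the automorphic induction of $\theta$ to $GL_2(\A_E)$. An automorphic representation of $D^\times$ is \emph{dihedral} if it is the Jacquet--Langlands transfer of a cuspidal $\Pi(\theta)$.

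\begin{theorem}\label{converse}
If {\rm (A)} holds, then for every $V$ some dihedral representation of $D^\times$ has non-zero $(\fg,K_\infty)$-cohomology with coefficients in $\Psi(V)$, where $\fg={\rm Lie}(G_\infty)$. If {\rm (A)} fails, no dihedral representation has non-zero $(\fg,K_\infty)$-cohomology with any finite dimensional coefficients.
\end{theorem}

\section{Proof}

Automorphic representations are irreducible and unitary. Two of them are in the same \emph{twist class} if they differ by a Hecke character. Implied constants depend on $D$, $V$ and the auxiliary data that we fix, but not on the varying level.

\subsection{Proof of Proposition~\ref{local}}
If $D=(a,b)_E$ with $a\in F$, then $a$ is not a square in $E_w$ for $w\in S$. So $F_v(\sqrt a)$ verifies $({\rm A}_v)$ at the places below $S$, and elsewhere the condition is empty. Conversely, if all $({\rm A}_v)$ hold, weak approximation gives a totally negative $a\in F$ which is not a square in any $E_w$, $w\in S$. Then $a$ is a non-square at every place where $D$ ramifies. Hence $E(\sqrt a)$ is a field which splits $D$, and $D=(a,b)_E$ for some $b$.

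For (1), the valuation of the discriminant is at least $\sum_{w|v}f_w(e_w-1)$. This is at least half the sum of the degrees $[E_w:F_v]$ over the ramified $w$. If $({\rm A}_v)$ fails, two different ramified quadratic extensions of $F_v$ each embed in some $E_w$, so that sum is at least four. For (2), take a ramified quadratic extension in the first case and the unramified one in the second. For (3), note that $F_v$ has three quadratic extensions if $v\nmid2$, and at least seven otherwise. Fields of total degree at most five over $F_v$ contain at most two of them altogether, unless one is biquadratic, in which case they contain three.

Finally, let $x\in D^\times$ have order $t\ge3$ modulo $E^\times$, and let $\bar x$ be its conjugate. Then $\zeta=x/\bar x$ is a root of unity of order $t$, with $\bar\zeta=\zeta^{-1}$. So $\zeta-\zeta^{-1}$ is a non-zero pure quaternion whose square is totally real. This gives (A). \qed

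\subsection{Reduction to a count of twist classes}
Let $D_k^+$ be the holomorphic discrete series of $SL_2(\R)$ of weight $k+1$. Let $\pi_{k,\C}$ be the restriction to $SL_2(\C)$ of the principal series with parameter
\begin{equation}\label{param}
(z/|z|)^k\oplus(z/|z|)^{-k}.
\end{equation}
Define $\pi_V=\otimes_w\pi_w$, where for $w\mid v$ the factor $\pi_w$ is $V_{k(v)}$, $D^+_{k(v)}$ or $\pi_{k(v),\C}$ according as $G(E_w)$ is $SU(2)$, $SL_2(\R)$ or $SL_2(\C)$. The relative Lie algebra cohomology of $\pi_w\otimes\Psi(V)_w$ is non-zero in degree $0$, in degree $1$, and in degrees $1$ and $2$, respectively \cite{BW,LS}. Let $m(\fn)$ be the multiplicity of $\pi_V$ in $L^2(\Gamma(\fn)\backslash G_\infty)$. The formulas of Matsushima and K\"unneth give
\begin{equation}\label{mats}
\dim H^i_{\rm cusp}(\Gamma\backslash M,{\mathcal L}_{\Psi(V)})\ge m(\fn)\qquad(s\le i\le s+r_2)
\end{equation}
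for every torsion-free $\Gamma$ of finite index in $\Gamma(\fn)$. So it suffices to bound $m(\fn)$ from below.

Let $K(\fn)$ be the principal congruence subgroup of level $\fn$ in the finite adelic points of $G$. By strong approximation,
\[ L^2(\Gamma(\fn)\backslash G_\infty)=L^2(G(E)\backslash G(\A_E))^{K(\fn)}. \]
Moreover, for fixed $\fn_0$ and for $\fm$ prime to $\fn_0$ and $S$,
\begin{equation}\label{volume}
\vol(\Gamma(\fn_0\fm)\backslash M)\asymp|SL_2(\cO_E/\fm)|\asymp (N\fm)^3.
\end{equation}

Say that a cuspidal representation $\Pi$ of $GL_2(\A_E)$ is \emph{of type $V$} if it is square integrable at the places of $S$, and if at each archimedean $w\mid v$ the restriction of its parameter to $\C^\times$ is a twist of (\ref{param}) with $k=k(v)$. At a real place such a parameter is irreducible, so $\Pi_w$ is a discrete series of weight $k(v)+1$. Hence $\Pi$ has a Jacquet--Langlands transfer $\Pi^D$ to $D^\times$ \cite{JL}, and the restriction of $\Pi^D_\infty$ to $G_\infty$ contains $\pi_V$. The transfer is injective and commutes with twists. Put
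\[ f(\Pi,\fn)=\dim(\Pi^D_f)^{K(\fn)}. \]
The next lemma uses the standard Fourier analysis of restriction to $SL_2$; compare \cite{LL}.

\begin{lemma}\label{count}
Let $\eta$ be a Hecke character of $E$ of order two. There is a positive integer $c$, divisible by $3$, with the following property. Let $\Pi_1,\dots,\Pi_t$ be of type $V$ and in distinct twist classes, and suppose that $\Pi_j\otimes\mu\simeq\Pi_j$ implies $\mu\in\{1,\eta\}$. Then for every $\fn$,
\[ m(c\fn)\ge\frac12\sum_jf(\Pi_j,\fn). \]
\end{lemma}

\begin{proof}
Let $\phi\in\Pi_j^D$ and $\phi'\in\Pi_{j'}^D$ be automorphic forms, with central characters $\omega$ and $\omega'$. For $g\in(D\otimes\A_E)^\times$ put
\[ \Phi(g)=\int_{G(E)\backslash G(\A_E)}\phi(xg)\overline{\phi'(xg)}\,dx. \]
All compact quotients are given measure one. The function $\Phi$ is left invariant under $G(\A_E)$ and $D^\times$. By the norm theorem of Hasse and Schilling, it factors through the reduced norm map onto the idele class group $C_E$. As a function there, it satisfies $\Phi(z^2y)=\omega(z)\overline{\omega'(z)}\Phi(y)$.

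Since $C_E/C_E^2$ is compact, $\Phi$ has a Fourier expansion in the characters $\mu$ with $\mu^2=\omega\overline{\omega'}$. The coefficient of $\mu$ is the Petersson product $\langle\phi,\phi'\cdot(\mu\circ\nrd)\rangle$, which vanishes unless $\Pi_j\simeq\Pi_{j'}\otimes\mu$. Let $R_j$ be the space of restrictions to $G(\A_E)$ of the forms in $\Pi_j^D$. It follows that the $R_j$ are mutually orthogonal. For $\phi'=\phi$ it follows that $\Phi=\|\phi\|^2+\beta\eta$ for some constant $\beta$.

Choose a finite adelic element $g_0$ with $\eta(\nrd g_0)=-1$. Then $\Phi(1)+\Phi(g_0)=2\|\phi\|^2$. So the $G_\infty$-equivariant map
\[ \Pi_j^D\to R_j\oplus R_j,\qquad \phi\mapsto\bigl(\phi(x),\phi(xg_0)\bigr) \]
is injective. Choose $c$ divisible by $3$ with $cg_0^{-1}\hat\Lambda g_0\subset\hat\Lambda$, where $\hat\Lambda$ is the profinite completion of $\Lambda$. Then $g_0^{-1}K(c\fn)g_0\subset K(\fn)$, so the map takes $K(\fn)$-fixed vectors to $K(c\fn)$-fixed vectors. Thus $\pi_V$ occurs at least $f(\Pi_j,\fn)/2$ times in $R_j^{K(c\fn)}$. Now sum over $j$.
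\end{proof}

As $3\mid c$, the groups $\Gamma(c\fn)$ are torsion-free, by Minkowski's lemma.

\subsection{Dihedral forms}\label{dihedral}
Assume (A), with $a$ totally negative. Put $F'=F(\sqrt a)$, a CM field, and $E'=E(\sqrt a)$. Let $\tau$ be the non-trivial automorphism of $E'/E$, let $\eta$ be the associated character, and let $c$ be as in Lemma~\ref{count}. No place of $S$ splits in $E'$.

We recall the following from \cite{JL,LL}. The local parameters of $\Pi(\theta)$ are induced from those of $\theta$, and $\Pi(\theta)$ is cuspidal if $\theta\ne\theta^\tau$. For cuspidal $\Pi(\theta)$,
\begin{equation}\label{fibre}
\Pi(\theta')\simeq\Pi(\theta)\otimes\mu\iff
\theta'\cdot(\mu\circ N_{E'/E})^{-1}\in\{\theta,\theta^\tau\}.
\end{equation}

Identify each archimedean completion $E'_u$ with $\C$ so that $\sqrt a$ lies in the upper half plane. Define
\[ \chi_\infty(z)=\prod_v\prod_{u|v}(z_u/|z_u|)^{k(v)}. \]
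The chosen embeddings with $u\mid v$ are exactly the extensions to $E'$ of one embedding $\sigma_v$ of $F'$. So for a unit $x$ of $E'$, with $y=N_{E'/F'}x$, we have $\chi_\infty(x)=\prod_v(\sigma_vy/|\sigma_vy|)^{k(v)}$. Since $F'$ is a CM field, $y/\bar y$ is a root of unity. Therefore $\chi_\infty$ has finite order on $\cO_{E'}^\times$.

For $w\in S$ choose a character $\chi_w$ of the units of $E'_w$ which is non-trivial on the elements of norm one. The character $\chi_\infty\prod_{w\in S}\chi_w$ is trivial on a subgroup of finite index in $\cO_{E'}^\times$. By Chevalley's theorem \cite{Ch}, this subgroup contains all units congruent to $1$ modulo some ideal $\mathfrak a$ prime to $S$. Consider the open group of ideles whose finite components are units congruent to $1$ modulo $\mathfrak a$. Our character is defined on this group and is trivial on the principal ideles in it. It therefore extends to a unitary Hecke character $\chi$ of $E'$.

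Let $\xi$ be any Hecke character of $E'$ of finite order, unramified above $S$. The quotient $\chi\xi/(\chi\xi)^\tau$ has archimedean part $\chi_\infty^2$, so it has infinite order. Hence $\Pi(\chi\xi)$ is cuspidal. A self-twist $\mu$ satisfies $\mu^2=1$, so (\ref{fibre}) shows that $\mu\in\{1,\eta\}$. At $w\in S$ the character $\chi\xi$ does not factor through the norm, so $\Pi(\chi\xi)_w$ is supercuspidal. The archimedean parameters restrict to (\ref{param}); at a complex place of $E$ this is because the two chosen embeddings above it are complex conjugate on $E$. Thus $\Pi(\chi\xi)$ is of type $V$. This proves the first half of Theorem~\ref{converse}, and with Lemma~\ref{count} it proves non-vanishing under (A).

We now count. Choose an ideal $\fn_1$, divisible by the primes of $S$ and by those ramified in $E'$, such that the conductor of $\chi$ divides $\fn_1\cO_{E'}$ and $f(\Pi(\chi),\fn_1)>0$. Put $\fn_0=c\fn_1$. Let $\fm=\prod\fp_w^{l_w}$ be prime to $\fn_0$. For $w\mid\fm$ write $q_w=N\fp_w$, and let $\eta(w)$ be $1$ or $-1$ according as $w$ is split or inert in $E'$.

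\begin{lemma}\label{dimension}
For every character $\xi$ of the ray class group of $E'$ modulo $\fm\cO_{E'}$,
\[ f(\Pi(\chi\xi),\fn_1\fm)\ge\prod_{w|\fm}q_w^{l_w-1}(q_w+\eta(w)). \]
\end{lemma}

\begin{proof}
We work place by place. Suppose $w\nmid\fm$. If $w$ does not split in $E'$, the unramified character $\xi_w$ factors through the norm, and $\Pi(\chi\xi)^D_w$ is a twist of $\Pi(\chi)^D_w$. If $w$ splits, the component is a principal series whose characters have conductor dividing $\fn_1$. In both cases there is a non-zero fixed vector.

Suppose $w\mid\fm$. Put $\rho=\Pi(\chi\xi)_w$ and drop the index $w$. If $w$ splits, $\rho$ is induced from two unitary characters of conductor dividing $\fp^l$. Its vectors fixed by $1+\fp^lM_2(\cO_w)$ form a space of dimension $|{\mathbb P}^1(\cO_w/\fp^l)|=q^{l-1}(q+1)$.

If $w$ is inert, let $\mu$ be a unitary character of $E_w^\times$ trivial on $1+\fp^l$. The parameter of $\rho\otimes\mu$ is induced from a character of conductor dividing $\fp^l$ of the unramified quadratic extension. So $\rho\otimes\mu$ has conductor dividing $\fp^{2l}$, and its central character $\omega$ is trivial on $1+\fp^l$. By Casselman's theorem \cite{Ca}, it has a non-zero vector on which each $(x_{ij})\in GL_2(\cO_w)$ with $x_{21}\in\fp^{2l}$ acts by $\omega(x_{22})$. Translate this vector by ${\rm diag}(\varpi^l,1)$, where $\varpi$ is a uniformizer. The translate transforms by the same rule under the elements of $GL_2(\cO_w)$ with $x_{12},x_{21}\in\fp^l$.

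Viewed in $\rho$, this vector is fixed by $1+\fp^lM_2(\cO_w)$, and ${\rm diag}(y,1)$ acts on it by $\mu(y)^{-1}$ for $y\in\cO_w^\times$. The $q^{l-1}(q-1)$ possible restrictions of $\mu$ to $\cO_w^\times$ thus give linearly independent vectors.
\end{proof}

Let $U$ be the group of units of $E'$ whose norm to $E$ is one. Since $E'$ is totally imaginary, Dirichlet's theorem shows that $U$ has rank $r_2$. Let $U(\fm)$ be its image in $(\cO_{E'}/\fm)^\times$. Let $T(\fm)$ be the image there of the product over $w\mid\fm$ of the local units of norm one. As these places are unramified in $E'$,
\[ |T(\fm)|=\prod_{w|\fm}q_w^{l_w-1}(q_w-\eta(w)). \]

Let $J$ be the kernel of the map from $T(\fm)$ to the ray class group. It consists of classes of global units, so it is generated by at most $d=[E:\Q]$ elements. If a unit $x$ represents an element of $J$, then $x^2\equiv x/x^\tau$ modulo $\fm$, and $x/x^\tau\in U$. Hence $|J|\le2^d|U(\fm)|$. The characters $\xi$ therefore have at least $2^{-d}|T(\fm)|/|U(\fm)|$ different restrictions to $T(\fm)$.

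If $\Pi(\chi\xi)$ and $\Pi(\chi\xi')$ are twists of each other, then $\xi'=\xi^{\pm1}$ on $T(\fm)$ by (\ref{fibre}). So the number of twist classes is at least half the number of restrictions. Lemmas \ref{count} and~\ref{dimension} now give, for all $\fm$ prime to $\fn_0$,
\begin{equation}\label{key}
m(\fn_0\fm)\ge\frac{\prod_{w|\fm}q_w^{2l_w}(1-q_w^{-2})}{2^{d+2}\,|U(\fm)|}
\ge\frac{(N\fm)^2}{2^{d+2}\,\zeta_E(2)\,|U(\fm)|}.
\end{equation}

\subsection{Proof of Theorem~\ref{coeff} under (A)}
By (\ref{mats}), (\ref{volume}) and (\ref{key}), it remains to find nested ideals $\fm$ for which $U(\fm)$ is small.

Suppose first that $r_2=1$, and take $\epsilon\in U$ of infinite order. The ideal $(\epsilon^t-1)$ is $\tau$-stable because $\epsilon^\tau=\epsilon^{-1}$. Its part prime to $\fn_0$ involves only unramified primes, so it equals $\fm_t\cO_{E'}$ for an ideal $\fm_t$ of $\cO_E$. Clearly $|U(\fm_t)|\le[U:\langle\epsilon\rangle]\,t$.

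By Kronecker's theorem some conjugate of $\epsilon$ has absolute value greater than one. Every conjugate $\alpha$ satisfies $\log|\alpha^t-1|\ge-O(\log t)$, by Baker's lower bound for linear forms in logarithms \cite[Theorem 3.1]{Ba}. At each of the finitely many primes dividing $\fn_0$, the valuation of $\epsilon^t-1$ is $O(\log t)$. Hence $\log N\fm_t\gg t$ for large $t$, and
\[ m(\fn_0\fm_t)\gg (N\fm_t)^2/\log N\fm_t. \]
Since $\fm_t$ divides $\fm_{2t}$, a subsequence of $t=2^j$ gives the required tower.

For general $r_2$ we use moduli whose unit groups have small exponent, an idea familiar from the study of Carmichael's function \cite{EPS}. Let $\fm$ prime to $\fn_0$ and $\delta>0$ be given. Let $h$ be the degree of the Galois closure of $E'/\Q$. Choose an integer $R$ with $(r_2+1)h\varphi(R)/R<\delta$, where $\varphi$ is Euler's function. Let $P$ be the product of the primes $p\le x$ which are prime to $\fn_0\fm$, congruent to $1$ modulo $R$, and completely split in $E'$. By Chebotarev's theorem,
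\[ \log P\ge(1+o(1))\frac{x}{h\varphi(R)}\qquad(x\to\infty). \]
The exponent of $(\cO_{E'}/P)^\times$ divides $R\cdot{\rm lcm}(1,\dots,\lfloor x/R\rfloor)$, whose logarithm is $(1+o(1))x/R$. As $U$ is generated by $r_2+1$ elements,
\[ |U(\fm P)|\le|U(\fm)|\exp\bigl((r_2+1+o(1))x/R\bigr)\le P^\delta \]
for large $x$. Repeating this step with $\delta\to0$ gives nested ideals $\fm_j$ with $|U(\fm_j)|=(N\fm_j)^{o(1)}$, as required. \qed

\subsection{Proof of Theorem~\ref{coeff} under (B)}
We carry out the argument of \cite{R2} for a family of forms, keeping track of the level. Let $L$ be the Galois closure of $E/F$. Choose a non-empty finite set $\Sigma$ of finite places of $F$, containing those below $S$ and those ramified in $L$, with $|\Sigma|+[F:\Q]$ even. Let $B$ be the totally definite quaternion algebra over $F$ whose finite ramification set is $\Sigma$. Put $G'=SL_1(B)$, and define subgroups $K'(\fm)$ using a maximal order.

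Choose distinct primes $\fp_1,\fp_2,\ldots$ of $F$ outside $\Sigma$, completely split in $L$ and of residue characteristic greater than $2[F:\Q]+1$, whose norms satisfy $\sum1/q_l<\infty$. Put $\fm_j=\fp_1\cdots\fp_j$ and $Q_j=q_1\cdots q_j$. Then $\prod_{l\le j}(q_l\pm1)\asymp Q_j$.

We need one local fact. In an infinite dimensional irreducible representation of $GL_2(F_{\fp_l})$, the vectors fixed by the principal congruence subgroup of level $\fp_l$ in $SL_2$ form a space of dimension
\begin{equation}\label{depth}
0,\quad q_l-1,\quad q_l\quad\text{or}\quad q_l+1.
\end{equation}
Indeed, as $q_l$ is odd, we can twist so that the central character is trivial on $1+\fp_l$. The space is then the fixed space of the principal congruence subgroup of $GL_2$. If it is non-zero, the representation has depth zero, and the three dimensions are those of the supercuspidal, special and principal series cases.

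\emph{Forms over $F$.} The finite groups $G'(F)\cap gK'(\fm_j)g^{-1}$ are $p$-groups, where $p$ is the residue characteristic of $\fp_1$. They are trivial since $p-1>2[F:\Q]$. So $G'(F)\backslash G'(\A_F)/K'(\fm_j)$ is a disjoint union of copies of the compact group $G'(F\otimes\R)$. Comparing volumes, their number is $\gg Q_j^3$. Hence $V$ occurs $\gg Q_j^3$ times in the functions on this space.

The quotient $G'(F)\backslash G'(\A_F)$ is a closed subset of the compact space $B^\times\R_{>0}\backslash(B\otimes\A_F)^\times$. Therefore restrictions of automorphic forms on $B^\times$ are dense in its continuous functions, and they span the finite dimensional space of $K'(\fm_j)$-fixed functions of type $V$. One dimensional representations give only constants.

For any other representation $\rho$, the space of restrictions is a quotient of $\rho$ and depends only on its twist class. If it contributes, then $\rho_\infty$ restricts to $V$, and it contributes at most $\dim\rho_f^{K'(\fm_j)}$ copies. In that case $\rho_v$ is a character for $v\in\Sigma$. At a finite place outside $\Sigma$ and $\fm_j$, it is a twist of an unramified representation, and its $SL_2(\cO_v)$-fixed vectors form a line. By (\ref{depth}), each twist class contributes $O(Q_j)$ copies of $V$. So for large $j$ there are $\gg Q_j^2$ contributing classes. Transfer one member of each to a cuspidal representation $\Pi$ of $GL_2(\A_F)$. It is special, that is, a twist of the Steinberg representation, at the places of $\Sigma$.

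\emph{Base change to $L$.} A cuspidal representation with a non-trivial self-twist is of the form $\Pi(\theta)$ \cite{LL}, and so has no special component. Base change restricts local parameters, and thus preserves special components. By \cite{L}, each $\Pi$ therefore stays cuspidal and without self-twists along a chain of cyclic extensions of prime degree from $F$ to $L$.

Distinct twist classes stay distinct at each step $L_2/L_1$. For if $\Pi'_{L_2}\simeq\Pi_{L_2}\otimes\mu$, the absence of self-twists makes $\mu$ Galois invariant. Then $\mu=\nu\circ N_{L_2/L_1}$ for some $\nu$. So $\Pi'_{L_1}$ and $\Pi_{L_1}\otimes\nu$ have the same base change, and they are twists of each other by \cite{L}.

\emph{Descent to $E$.} Rajan's theorem (\cite{R1}, \cite[Theorem 3]{CR}) says that a cuspidal representation invariant under the Galois group of a solvable extension is, up to a twist, the base change of a cuspidal representation. So there is a cuspidal $\Pi_E$ over $E$ whose base change to $L$ is a twist of $\Pi_L$. The $\Pi_E$ lie in distinct twist classes. Comparing local parameters over $L$, we find for a place $w$ of $E$ above $v$:
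\begin{itemize}
\item if $v$ is archimedean, the parameter of $\Pi_{E,w}$ on $\C^\times$ is a twist of (\ref{param}) with $k=k(v)$;
\item if $v\in\Sigma$, then $\Pi_{E,w}$ is special;
\item if $v\mid\fm_j$, then $v$ splits completely in $L$, and $\Pi_{E,w}$ is a twist of $\Pi_v$;
\item otherwise $v$ is unramified in $L$, so inertia acts by scalars and $\Pi_{E,w}$ is a twist of an unramified representation.
\end{itemize}
Thus $\Pi_E$ is of type $V$ and has no self-twist. Let $\fn_1$ be the product of the primes of $E$ above $\Sigma$. There are $n$ places of $E$ above each $\fp_l$, so (\ref{depth}) gives
\[ f(\Pi_E,\fn_1\fm_j)\ge\prod_{l\le j}(q_l-1)^n\gg Q_j^n. \]
Lemma~\ref{count}, with any $\eta$, yields $m(c\fn_1\fm_j)\gg Q_j^{n+2}$. By (\ref{volume}) the volume at this level is $\asymp Q_j^{3n}$, and (\ref{mats}) completes the proof. \qed

\subsection{End of the proof of Theorem~\ref{converse}}
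Let $E'/E$ be any quadratic extension, with non-trivial automorphism $\tau$. Suppose that a cuspidal $\Pi(\theta)$ transfers to $D^\times$, and that the transfer has non-zero cohomology for some coefficients. By the classification of unitary cohomological representations \cite{BW}, $\Pi(\theta)$ is a discrete series at each real place, and at each complex place its parameter is a twist of (\ref{param}) for some $k\ge1$. So $E'$ is totally imaginary, and every archimedean component of $\lambda=\theta/\theta^\tau$ has the form $(z/\bar z)^{\pm k}$ with $k\ge1$.

Thus $\lambda$ is an algebraic Hecke character. Its exponents $n_\sigma$, indexed by the embeddings $\sigma:E'\to\C$, satisfy $n_{\sigma\tau}=-n_\sigma\ne0$. By the theorem of Artin and Weil \cite{W}, the exponents of an algebraic Hecke character are constant if the field has no CM subfield, and otherwise depend only on the restriction of $\sigma$ to the maximal CM subfield. Hence $E'$ has a maximal CM subfield $F'$, on which $\tau$ acts non-trivially.

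On $F'$ the involution $\tau$ commutes with complex conjugation. So there is a non-zero $x\in F'$ with $x^\tau=-x$ and $\bar x=\pm x$. Then $a=x^2$ is a totally real element of $E$, and $E'=E(\sqrt a)$. At each place where $D$ ramifies, $\Pi(\theta)$ is square integrable, so that place does not split in $E'$. Therefore $E(\sqrt a)$ splits $D$, and (A) holds. \qed

\end{document}
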